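\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Assumption}[Thm]{Assumption}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\U}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
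\newcommand{\sP}{\mathscr P}
\newcommand{\sW}{\mathsf W}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\ub}{\underline\beta}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bs}{\backslash}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{A Gross--Zagier formula for unitary Friedberg--Jacquet cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The subgroup $\U(n)\times\U(n-1,1)$ defines cycles of codimension $n$ on the Shimura variety of $\U(2n-1,1)$. In the setting of the arithmetic inner product formula of Li and Liu, we express their heights through the central derivative of a symplectic $L$-function of degree $2n$, and we show that the local factors can be made non-zero. The main step is an Euler factorization of the unitary Shalika period for every cuspidal representation of $\U(n,n)$ with cuspidal base change, generic or not. It comes from a comparison of relative trace formulas that needs no stabilization and no local hypotheses.
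\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Leslie, Xiao and Zhang \cite{LXZ1,LXZ2} proposed the period over $\U(n)\times\U(n)\subset\U(2n)$ as a higher rank form of Waldspurger's toric period. Under local hypotheses, they showed that it detects the central value of a symplectic $L$-function. When the root number is $-1$, the same subgroup defines algebraic cycles on a unitary Shimura variety. These generalize Heegner points, and cycles of this type give the Euler system of Graham and Shah \cite{GS}. In this paper we prove that their heights compute the central derivative.

\subsection{Main global results}

Let $E/F$ be a quadratic extension of number fields with character $\eta$, and let $G=\U(n,n)$ be the quasi-split unitary group. A cuspidal representation $\Pi$ of $\GL_{2n}(\A_E)$ has a \emph{symplectic descent} if $\Pi=\BC(\pi_0)$ for a cuspidal $\pi_0$ on $\GL_{2n}(\A_F)$ whose exterior square $L$-function has a pole at $1$. We then have the finite non-zero numbers
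\[
\cL^S=\frac{L^S(1,\pi_0,\wedge^2\otimes\eta)}{L^S(1,\pi_0,\mathrm{Sym}^2)},\qquad \Delta^S=\prod_{i=1}^{2n}L^S(i,\eta^i).
\]
Here $S$ is a finite set of places outside which all data are unramified. In the formulas below, test functions are factorizable and equal to the unit of the spherical Hecke algebra outside $S$. Measures are fixed in \S\ref{ss:measures}, and $f^*(g)=\overline{f(g^{-1})}$.

The local factors are defined by a character identity. The Jacquet--Shalika integrals of $\pi_{0,v}$ give a generalized function $j_v$ of a characteristic polynomial. We write $J_v$ and $J_v^V$ for the relative characters, on $G(F_v)$ and on the unitary group of a $2n$-dimensional space $V$, that equal $j_v$ on the regular set (Definition \ref{def:J}). Their existence and uniqueness are part of our results. They are sums of terms $J_{\pi_v}$ and $J^V_{\pi_v}$ indexed by the local packet.

For the height formula we work under \cite[Assumption 1.3]{LL2}, with root number $-1$.

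\begin{Assumption}\label{as}
$E/F$ is a CM extension with $F\ne\Q$, split at the $2$-adic places, and the primes ramified in $E$ are unramified over $\Q$. The cuspidal representation $\pi$ of $G(\A_F)$ is tempered and satisfies:
\begin{enumerate}
\item at each real place it is the holomorphic discrete series obtained as the theta lift of the trivial representation of the positive definite $\U(2n)$;
\item at each non-split finite place it is spherical for the stabilizer of $\cO_{E_v}^{2n}$, except at a set $S_\pi$ of inert places, unramified over $\Q$, where it is almost unramified;
\item $S_\pi$ and the split places where $\pi$ ramifies lie in the set of \cite[Definition 1.1]{LL2} (this is automatic if $E$ contains an imaginary quadratic field);
\item $n[F:\Q]+|S_\pi|$ is odd.
\end{enumerate}
If $S_\pi\neq\emptyset$, we also assume \cite[Hypothesis 6.6]{LL1}, which describes the Galois action on the middle cohomology of the Shimura variety.
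\end{Assumption}

Let $V$ be the Hermitian space of dimension $2n$ that has signature $(2n-1,1)$ at one real place, is positive definite at the others, and among the finite places is non-split exactly at $S_\pi$. Let $X_L$ be the Shimura variety of $G_V=\U(V)$. Take a totally positive $W\subset V$ of dimension $n$ and put $H=\U(W)\times\U(W^\perp)$. For $f\in C_c^\infty(G_V(\A_f)/L)$ with $L$ neat, the \emph{Friedberg--Jacquet cycle} is
\begin{equation}\label{eq:cycle}
Z_W(f)=\sum_{g\in H(\A_f)\bs G_V(\A_f)/L}\Big(\int_{H(\A_f)}f(hg)\,dh\Big)\big[\mathrm{Sh}(H)_{H(\A_f)\cap gLg^{-1}}\xrightarrow{\ g\ }X_L\big]
\end{equation}
in $\mathrm{CH}^n(X_L)_{\mathbb C}$. Let $Z_W(f)_\pi$ be its Hecke component along the theta lift of $\pi$ (see \S\ref{ss:GZ}), and let $\langle\ ,\ \rangle$ be Beilinson's height pairing, normalized as in \cite[Theorem 1.5]{LL2}.

\begin{Thm}\label{thm:GZ}
Let $\pi$ satisfy Assumption \ref{as}, and suppose that $\Pi=\BC(\pi)$ is cuspidal.
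\begin{enumerate}
\item If $\Pi$ has no symplectic descent, then $Z_W(f)_\pi=0$ for all $W$ and $f$.
\item If $\Pi$ has a symplectic descent, then
\[
\langle Z_W(f_1)_\pi,Z_W(f_2)_\pi\rangle=2\,C_n^{[F:\Q]}\,\frac{\cL^S}{\Delta^S}\,(L^S)'(1/2,\Pi)\prod_{v\in S,\ v\nmid\infty}J^V_{\pi_v}(f_{1,v}*f_{2,v}^*),
\]
where $C_n$ is a non-zero constant depending only on $n$.
\item In that case there is a $W$ for which all the distributions $J^V_{\pi_v}$ are non-zero. Hence $L'(1/2,\Pi)\ne0$ if and only if some $Z_W(f)_\pi$ has non-zero height.
\end{enumerate}
\end{Thm}

For $n=1$ this is a case of the Gross--Zagier formula \cite{GZ,YZZ}. When $n$ and $[F:\Q]$ are odd, the theorem applies, with $S_\pi=\emptyset$, to the symmetric powers $\mathrm{Sym}^{2n-1}$ of elliptic curves in \cite[Example 1.10]{LL2}.

The arithmetic input is the inner product formula of Li and Liu \cite{LL1,LL2}, together with Raum's proof \cite{Raum} that Kudla's generating series is modular. These give the heights of arithmetic theta lifts. The cycle \eqref{eq:cycle} is the image of the generating series under the \emph{unitary Shalika period}
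\[
\sP_\beta(\varphi)=\int_{[\U(\beta)]}\int_{[\Herm_n]}\varphi(\bn(b)\bm(h))\,\psi(-\tr\beta b)\,db\,dh ,
\]
where $\beta$ is a Gram matrix of $W$. So we must compute this period on holomorphic forms, which are not generic when $n>1$, in a situation where the central value vanishes. Most of the paper is devoted to the next theorem, in which $E/F$ is arbitrary.

\begin{Thm}\label{thm:Sh}
Let $\pi$ be a cuspidal representation of $G(\A_F)$ with cuspidal base change $\Pi$, and let $\beta_1,\beta_2\in\Herm_n(F)$ be invertible.
\begin{enumerate}
\item If $\Pi$ has no symplectic descent, all Shalika periods vanish on $\pi$.
\item If $\Pi$ has a symplectic descent, then, summing over an orthonormal basis of $\pi$,
\[
\sum_\varphi\sP_{\beta_1}(\pi(f)\varphi)\overline{\sP_{\beta_2}(\varphi)}=2\,\cL^S\prod_{v\in S}J_{\pi_v}(f_v).
\]
\item In that case some cuspidal representation with base change $\Pi$ has a non-zero Shalika period.
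\end{enumerate}
\end{Thm}

The same local factors appear in the counterpart of Theorem \ref{thm:GZ} for periods. We need it for definite spaces in order to prove that $C_n\neq0$.

\begin{Thm}\label{thm:per}
Let $V=W\oplus W^\perp$ be any Hermitian space with $\dim W=\dim W^\perp=n$, and let $\Pi$ be cuspidal. The period $\sP_H$ over $[H]$ vanishes on the cusp forms of $G_V$ with weak base change $\Pi$ unless $\Pi$ has a symplectic descent. If it has one, then, summing over an orthonormal basis of these forms,
\[
\sum_\varphi\sP_H(f\cdot\varphi)\overline{\sP_H(\varphi)}=2\,\cL^S\,L^S(1/2,\Pi)\prod_{v\in S}J_v^V(f_v).
\]
\end{Thm}

Furusawa and Morimoto \cite{FM} characterized the non-vanishing of Shalika periods of generic forms for $n=2$. That $H$-distinction forces $L(1/2,\Pi)\ne0$ is studied in \cite{PWZ,CG}, and we use the theta relation between the two periods from \cite{CG}. The quotient $\cL^S$ already occurs on the linear side of \cite{LXZ2}. The factorizations above are not formal: by results of Beuzart-Plessis and Wan (see \cite[\S4]{CG}), the local multiplicities can exceed one.

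\begin{Rem}
We do not evaluate $C_n$, and we do not compare $J_v$ with the Plancherel normalization of Sakellaridis and Venkatesh. We use Mok's classification \cite{Mok}, and so inherit its dependence on the twisted weighted fundamental lemma.
\end{Rem}

\subsection{The relative trace formulas}

We restrict Siegel Eisenstein series on $\U(2n,2n)$ and $\GL_{4n}$ to $G\times G$ and $\GL_{2n}\times\GL_{2n}$, take Shalika periods in both variables, and compare. The comparison differs from that of \cite{LXZ2} in three ways.

First, the spectral weight is $L(s+1/2,\Pi)$ with $\Re s$ large, so it does not vanish. This requires a fundamental lemma for Siegel series (Proposition \ref{prop:Siegel}).

Second, we insert a sum over the vectors of a Hermitian space. All regular stabilizers then become trivial, so the relative endoscopy of \cite{Leslie,HL} is not needed. A limit removes the vector afterwards. This is a global version of Xiao's use of the Jacquet--Rallis transfer \cite{Xiao}.

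Third, at the bad places we use only test functions with regular support. This loses nothing, because relative characters are determined by their restriction to the regular set (Theorem \ref{thm:reg}). We isolate $\Pi$ with the multipliers of \cite{BPLZZ}, after showing by a global argument that they preserve transfer.

\subsection{The organization of the paper}

Notation is fixed in \S\ref{s:prelim}. In \S\ref{s:geom} we match orbits and prove the fundamental lemma. Local relative characters are studied in \S\ref{s:spec}, and the trace formulas in \S\ref{s:RTF}. The three theorems are proved in \S\ref{s:proofs}. The appendix contains the regularity theorem.

\section{Preliminaries}\label{s:prelim}

\subsection{Unitary groups}

Let $R$ be either $E$ (the \emph{unitary side}) or $F\times F$ (the \emph{linear side}), with involution $a\mapsto\bar a$, and put $a^*={}^t\bar a$. When both sides appear, objects on the linear side carry a prime. Let $\chi$ be the character of $\A_R^\times$ that is trivial on the unitary side and is $(a_1,a_2)\mapsto\eta(a_2)$ on the linear side. Put
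\begin{gather*}
\Herm_m=\{b\in M_m(R):b^*=b\},\qquad \U(\beta)=\{h:h^*\beta h=\beta\},\\
G_m=\{g\in\GL_{2m}(R):gw_mg^*=w_m\},\qquad w_m=\sm0{1_m}{-1_m}0 .
\end{gather*}
The Siegel parabolic $P_m$ is generated by $\bm(a)=\diag(a,a^{*-1})$ and $\bn(b)=\sm1b01$. We write $G=G_n$. On the linear side the first projection identifies $G_m$, $\Herm_m$, $\U(1_n)$ with $\GL_{2m}$, $M_m$, $\GL_n$. Column and row vectors are denoted by $F^n$ and $F_n$.

We fix a pair $\ub=(\beta_1,\beta_2)$ of invertible elements of $\Herm_n$, always $(1,1)$ on the linear side. The Shalika subgroup $Q_i=\{\bn(b)\bm(h):h\in\U(\beta_i)\}$ has the character $\psi_i=\psi(\tr\beta_ib)$, where $\psi$ is the standard character of $\A_F/F$. We write $\varphi_\beta(h)$ for the inner integral in the definition of $\sP_\beta$. On the linear side, automorphic forms have trivial central character, and Shalika periods and Petersson products are taken modulo the center.

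We choose a place of $E$ above each split place, and an extension to $E$ of each complex embedding of $F$. This identifies the two sides at split places, and it identifies their infinitesimal characters.

\subsection{Measure conventions}\label{ss:measures}

Locally, $\Herm_m$ has the self-dual measure for $\psi(\tr bb')$, and a Hermitian space has the self-dual measure for $\psi(\tr_{R/F}(x,y))$. We give $R^n$ the form $\beta_1$, and $M_n(R)$ the form $\tr(\beta_1^{-1}Z\beta_2^{-1}Z^*)$. If $\dim V=m$, then $\U(V)$ acts simply transitively on each non-empty fiber of the Gram map $V^m\to\Herm_m$ over an invertible matrix. We give it the fiber measure, which does not depend on the fiber.

The set $S$ contains the archimedean and $2$-adic places. Outside $S$, the extension $E/F$ and $\psi$ are unramified and the $\beta_i$ are unimodular. Adelic unitary groups get the above measures at $v\in S$, and the measures giving volume one to a hyperspecial subgroup $K_v$ at $v\notin S$. On $G_V$ this is $\Delta^S$ times the Tamagawa measure. Unipotent groups get Tamagawa measures.

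\subsection{Degenerate principal series}

Let $I(s)$ be the representation of $G_{2n}$ unitarily induced from the character $\chi|\cdot|_R^s\circ\det$ of $P_{2n}$. For $\Phi\in I(s)$ and $Z\in M_n(R)$ put
\[
\Wh_T(\Phi)=\int_{\Herm_{2n}}\Phi(w_{2n}\bn(B))\psi(-\tr TB)\,dB,\qquad T(Z)=\begin{pmatrix}\beta_1&Z\\Z^*&\beta_2\end{pmatrix}.
\]
Let $\iota:G\times G\to G_{2n}$ be the doubling embedding. It sends $(\bn(b_1)\bm(a_1),\bn(b_2)\bm(a_2))$ to $\bn(\diag(b_1,-b_2))\bm(\diag(a_1,a_2))$. For $h_i\in\U(\beta_i)$,
\begin{equation}\label{eq:equiv}
\Wh_{T(Z)}\big(\iota(\bm(h_1),\bm(h_2))\Phi\big)=\chi(\det h_1h_2)\,\Wh_{T(h_1^*Zh_2)}(\Phi).
\end{equation}
With $\delta\in\mathrm{Sp}_{4n}(\mathbb Z)$ the usual representative of the open orbit, define $\Phi^\flat$ on $G$ by
\[
\Phi(\delta\iota(g_1,g_2))=\chi(\det g_2)\,\Phi^\flat(g_1^{-1}g_2).
\]
Every element of $C_c^\infty(G(F_v))$ is $\Phi^\flat$ for a section supported on the open orbit. For $v\notin S$ let $\Phi_v^\circ$ be the spherical section with $\Wh_1(\Phi_v^\circ)=1$. The unramified doubling computation \cite{GPSR,Yam} gives
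\begin{equation}\label{eq:doubling}
\pi_v(\Phi_v^{\circ\flat})=L(s+1/2,\BC(\pi_v))\,\pi_v(\one_{K_v}),
\end{equation}
where on the linear side $\pi_v$ is assumed self-dual.

Let $\phi\in C_c^\infty(M_n(R_v))$ be supported where $T(Z)$ is invertible. Extend it to a test function $\tilde\phi$ on the invertible elements of $\Herm_{2n}(F_v)$. We let $\Phi_{\phi,s}$ be the section that vanishes off the big cell and has $\Wh_T(\Phi_{\phi,s})=\tilde\phi(T)$. It is a Schwartz function on the big cell and is entire in $s$. The choice of $\tilde\phi$ will not matter.

\subsection{Packets}\label{ss:packets}

By \cite[Theorem 2.5.2]{Mok}, cuspidal representations of quasi-split unitary groups have isobaric base changes. If the base change $\Pi$ is cuspidal, the cusp forms on $G$ with base change $\Pi$ form the multiplicity free sum $\cA_\Pi$ of all $\bigotimes_v\pi_v$, where $\pi_v$ runs over the finite local packet of $\Pi_v$ and is almost always spherical. A cuspidal $\Pi$ with a symplectic descent is such a base change. The $\pi_v$ have the infinitesimal character of $\Pi$. They are \emph{almost tempered}: their exponents are less than $1/2$ in absolute value.

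We also use Ramakrishnan's theorem \cite[Theorem A]{Ram}: an isobaric representation over $E$ is determined by its components above almost all split places.

\section{Geometric preliminaries}\label{s:geom}

\subsection{Invariant theory}

The group $\U_{\ub}=\U(\beta_1)\times\U(\beta_2)$ acts on $Y=M_n(R)\times R^n$ by $(Z,r)h=(h_1^*Zh_2,h_1^{-1}r)$. Put
\[
x=\beta_1^{-1}Z\beta_2^{-1}Z^*,
\]
and let $c(Z)$ be the characteristic polynomial of $x$. We call $Z$ \emph{regular} if $c(Z)$ has simple roots different from $0$ and $1$. Then $T(Z)$ is invertible. Let $\cC$ be the variety of such polynomials. We call $(Z,r)$ regular if moreover $r,xr,\dots,x^{n-1}r$ is a basis of $R^n$. The invariants of $(Z,r)$ are $c(Z)$ and the numbers $r^*\beta_1x^ir$ for $0\le i<n$. Let $\cB$ be the open subset of affine $2n$-space formed by the invariants of regular elements. Then $Y^\reg\to\cB$ is a $\U_{\ub}$-torsor.

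On the linear side, $Z=(A,{}^tB)$, $r=(u,{}^tw)$ and $x=AB$, and the regular rational orbits are in bijection with $\cB(F)$. On the unitary side, a point of $\cB(F)$ determines the Gram matrix $(r^*\beta_1x^{i+j}r)_{i,j}$, and hence $(\beta_1,x,r)$ up to isometry. The equation $Z\beta_2^{-1}Z^*=\beta_1x$ then determines $(\beta_2,Z)$ up to isometry. So, locally and globally,
\begin{equation}\label{eq:orbits}
\cB(F)=\bigsqcup_{\ub}Y^\reg(F)/\U_{\ub}(F),
\end{equation}
where $\ub$ runs over pairs of isometry classes. Locally, on the part indexed by $\ub$,
\begin{equation}\label{eq:signs}
\eta(\det x)=\eta(\det\beta_1\beta_2),\qquad \eta\big(\det(r^*\beta_1x^{i+j}r)\big)=\eta(\det\beta_1).
\end{equation}

\subsection{Orbital integrals and transfer}

We work over $F_v$, or over $F_\infty$. The transfer factor is $\Omega=1$ on the unitary side and
\[
\Omega(A,B,u,w)=\eta(\det A)\,\omega(x,w),\qquad \omega(x,w)=\eta\big(\det(w;wx;\dots;wx^{n-1})\big),
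\]
on the linear side. Then $\Omega(yh)=\chi(\det h_2)\Omega(y)$. For $a\in\cB(F_v)$ set
\[
\Orb(\phi,a)=\int_{\U_{\ub}(F_v)}(\Omega\phi)(yh)\,dh,
\]
where $y$ has invariants $a$. If there is no such $y$, the value is $0$. Two functions \emph{match} if their orbital integrals agree on $\cB(F_v)$.

A \emph{regular function} is an element of $C_c^\infty$ of the regular set. Since $Y^\reg\to\cB$ is a torsor, every regular $\phi$ matches some regular $\phi'$. Our measures are absolute values of differential forms over $\overline{F}_v$, and over that field the two sides are isomorphic. So they induce the same quotient measure on $\cB(F_v)$. For matching regular functions and any generalized function $j$ on $\cC(F_v)$, it follows that
\begin{equation}\label{eq:push}
\int_Yj(c(Z))\,\phi(y)\,dy=\int_{Y'}j(c(Z))\,\Omega(y)\phi'(y)\,dy .
\end{equation}

A \emph{test datum} is a Schwartz function $\cF$ on $R_v^n$ with values in $I(s)$. Its orbital integrals are those of $\phi_\cF(Z,r)=\Wh_{T(Z)}(\cF(r))$. A regular function $\phi$ on $Y$ gives the \emph{regular datum} $r\mapsto\Phi_{\phi(\cdot,r),s}$, where we choose $\tilde\phi$ smoothly in $r$ and without enlarging the support in $r$. For $v\notin S$ the \emph{basic datum} is $\Phi_v^\circ\otimes\one_{\cO_R^n}$.

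Translation by $\iota(\bm(a_1),\bm(a_2))$ transports data between isometric pairs $\ub$. For $v\notin S$ we can reach $\ub=(1,1)$ with integral $a_i$. At a split place with $\ub=(1,1)$, every datum matches itself.

\subsection{The fundamental lemma}

In this subsection $E/F$ is an unramified extension of $p$-adic fields, $p$ is odd and $\psi$ is unramified. Let $\cO$, $\varpi$, $q$ be the ring of integers, a uniformizer and the residue cardinality of $F$.

\begin{Thm}\label{thm:FL}
For $\Re s\gg0$ the two basic data match.
\end{Thm}

For invertible $T\in\Herm_m$, let $D_m(T;X)$ be the normalized Siegel series. It vanishes unless $T$ is integral. On the unitary side, let $\Lambda$ be a lattice with Gram matrix $T$. Then
\[
D_m=\sum_{\Lambda\subset\Lambda_1\subset\Lambda_1^\vee}X^{2\ell(\Lambda_1/\Lambda)}\prod_{i=0}^{t(\Lambda_1)-1}(1-(-q)^iX),\qquad
D'_m=\sum_{T\cO^m\subset\Lambda_1\subset\cO^m}(-X)^{\ell(\cO^m/\Lambda_1)},
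\]
where $\ell$ is the length and $t(\Lambda_1)$ is the number of generators of $\Lambda_1^\vee/\Lambda_1$. Adding a unimodular summand to $T$ changes neither polynomial. Let $-\nu(B)$ be the least valuation of a minor of $B$, the empty minor included. For small $X$,
\begin{equation}\label{eq:Siegel}
D_m(T;X)=\gamma_m^{-1}\int_{\Herm_m}\xi^{\nu(B)}\psi(-\tr TB)\,dB,\qquad \xi=(-q)^{-m}X,\quad \xi'=-q^{-m}X,
\end{equation}
where $\gamma_m$ is the value of the integral at $T=1$. On the unitary side this is the formula of Cho and Yamauchi \cite[\S3 and Theorem 3.5.1]{LZ}. On the linear side, multiply the integral by $\sum_{\Lambda_1\subset\cO^m}\xi'^{\,\ell(\cO^m/\Lambda_1)}$ and use orthogonality of characters. In particular $\Wh_T(\Phi^\circ)=D_{2n}(T;q^{-2s})$.

We use the Jacquet--Rallis orbital integrals on $\Herm_m\times R^m$ for the group $\U(1_m)$, with transfer factor $\omega$. For a pair $(f,f')$, let $\partial(f,f')$ be the linear orbital integral minus the unitary one, viewed as a function of the regular invariants. The unitary term is $0$ on invariants that belong to the non-split Hermitian space. By Zhang's theorem (\cite[Theorem 4.17]{Zh}, \cite[Proposition 1]{BP}), the condition $\partial=0$ on locally constant compactly supported functions is preserved by the Fourier transform in the vector variable. Hence it is preserved by the Weil representation of $\mathrm{SL}_2(F)$ in that variable. We apply this after cutting off the determinant of the matrix variable to a compact open subset of $F^\times$.

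\begin{Prop}\label{prop:Siegel}
The functions $D_m(x;X)\one_{\cO_R^m}(r)$ on the two sides satisfy $\partial=0$ wherever $\det x\ne0$.
\end{Prop}

\begin{proof}
The claim is polynomial in $X$, so we take $X$ small and non-zero. We argue by induction, the case $m=0$ being trivial. Put $k=m-1$.

\emph{Step 1.} Write $T=\sm yz{z^*}a$ with $y\in\Herm_k$ invertible. We claim that for each $a$, the functions $D_m$ of $(y,z)$ satisfy $\partial=0$ for the group $\U(1_k)$.

Both vanish if $a\notin\cO$. If $a$ is a unit, then $D_m(T)=D_k(y-a^{-1}zz^*)\one(z)$. The substitution $y\mapsto y-a^{-1}zz^*$ is equivariant, preserves $\omega$, and has the same effect on the invariants of both sides. So the claim holds for such $a$ by induction, and the difference is supported on $a\in\varpi\cO$.

By \eqref{eq:Siegel}, the Fourier transform of $D_m$ in $(z,a)$ is
\[
g_t(y,e)=\gamma_m^{-1}\int_{\Herm_k}\xi^{\nu(B)}\psi(-\tr yb)\,db,\qquad B=\begin{pmatrix}b&e\\e^*&t\end{pmatrix}.
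\]
For fixed $t$, the transform in $a$ alone is supported on integral $(y,z)$, and it is locally constant because $D_m$ is invariant under $\GL_m(\cO_R)$. So Zhang's theorem applies, and $\partial_t=\partial(g_t,g'_t)$ depends only on $t$ modulo $\varpi^{-1}\cO$.

Up to sign, the minors of $\sm{b-ee^*/t}{e/t}{e^*/t}{-1/t}$ are those of $B$ divided by $t$. Therefore
\begin{equation}\label{eq:FE}
g_t(y,e)=\xi^{-\val t}\,\psi(-e^*ye/t)\,g_{-1/t}(y,e/t),
\end{equation}
and the same holds for $g'$ with $\xi'$. Scaling $e$ by $t$ multiplies $\omega$ by $\eta(t)^k$, while $\xi'=(-1)^k\xi$. So $\partial_t$ also satisfies \eqref{eq:FE}.

If $t$ is a unit, then $g_t=g_{-1/t}=g_0$ and $g_0(y,e/t)=g_0(y,e)$. Thus \eqref{eq:FE} shows that $g_0$ and $g_0'$ are supported on $e^*ye\in\cO$. Taking $t=\varpi$ gives
\[
|\partial_0(y,e)|=|\xi|^{-1}|\partial_0(y,e/\varpi)|.
\]
If $k=0$, this forces $\partial_0=0$. If $k>0$, iteration shows that $\partial_0$ is supported on $e^*ye=0$, so again $\partial_0=0$ by local constancy. By \eqref{eq:FE}, $\partial_t=0$ for all $t$. Fourier inversion proves the claim.

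\emph{Step 2.} This is the argument of Beuzart-Plessis \cite{BP}; compare \cite[\S5]{Leslie}. If $r^*r$ is a unit, we may take $r$ to be a multiple of the last basis vector. The orbital integral of $D_m\otimes\one$ at $(x,r)$ is then the $\U(1_k)$-orbital integral of $D_m$ at $x$, with the same transfer factor. By Step 1 and local constancy, the difference $\partial$ is supported on $r^*r\in\varpi\cO$.

Hence, modulo pairs with $\partial=0$, our pair is fixed by $\sm1{\varpi^{-1}\cO}01$ in the Weil representation. It is also fixed by the Fourier transform. These elements generate $\mathrm{SL}_2(F)$. So $\partial$ is supported on $r^*r=0$, and therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FL}]
Take $\ub=(1,1)$ and $X=q^{-2s}$. Then $\phi_\cF(Z,r)=\one(Z)D_n(1-x;X)\one(r)$. The integral of $\one(Z)$ over $h_2$ counts the self-dual lattices containing a lattice with Gram matrix $x$. This number is $D_n(x;1)$, which vanishes when $\val\det x$ is odd. On the linear side the integral of $\Omega\cdot\one(Z)$ over $h_2$ is $\omega(x,w)D'_n(x;1)$. So we must show that $\partial=0$ for
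\[
D_n(x;1)\,D_n(1-x;X)\,\one(r).
\]
Both orbital integrals are sums over $x$-stable lattices, so we may assume that $c(Z)$ is integral. By Hensel's lemma $x=x_0\oplus x_1$, where $x_0$ is topologically nilpotent and $x_1$ has unit determinant. Every $x$-stable lattice splits accordingly. The resultant of the two factors is a unit, so $\omega$ is multiplicative. Each orbital integral is therefore the product of those of $D(x_0;1)\one(r_0)$ and $D(1-x_1;X)\one(r_1)$. Apply Proposition \ref{prop:Siegel} to both factors.
\end{proof}

\section{Spectral preliminaries}\label{s:spec}

\subsection{The Jacquet--Shalika integral}

Let $\pi_0$ be a symplectic descent of a cuspidal $\Pi$, so that $\pi_0\not\simeq\pi_0\otimes\eta$. For $\mu\in\{1,\eta\}$, $\varphi\in\pi_0$ and a Schwartz function $\Psi$ on row vectors, put
\[
\mathrm{JS}(\sigma,\varphi,\Psi,\mu)=\int_{[\GL_n]}\varphi_1(g)\sum_{0\ne w\in F_n}\Psi(wg)\,\mu(\det g)|\det g|^\sigma\,dg .
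\]
By \cite[\S\S6--8]{JS}, this is $L^S(\sigma,\pi_0,\wedge^2\otimes\mu)$ times the product over $v\in S$ of
\[
\mathrm{JS}_v(\sigma,\sW,\Psi,\mu)=\int_{N_n\bs\GL_n}\int_{\mathfrak b_n\bs M_n}\sW(\varsigma\,\bn(b)\bm(g))\psi(-\tr b)\Psi(e_ng)\mu(\det g)|\det g|^\sigma\,db\,dg .
\]
Here $\sW$ is the local Whittaker function, $\mathfrak b_n$ is the space of upper triangular matrices, and $\varsigma$ is the shuffle permutation. The local integrals converge near $\sigma=1$ and are not identically zero at $\sigma=1$.

For $\mu=1$ the residue at $\sigma=1$ is $\frac{\kappa}{n}\sP_1(\varphi)\int\Psi$, where $\kappa$ is the volume of $F^\times\bs\A_F^1$. Hence
\[
\mathrm{JS}_v(1,\sW,\Psi,1)=\ell_v(\sW)\textstyle\int\Psi
\]
for a non-zero Shalika functional $\ell_v$. By the same residue computation, $\sP_1$ vanishes on cuspidal representations that are not symplectic. For $\mu=\eta$ there is no pole, so
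\begin{equation}\label{eq:twistzero}
\int_{[\GL_n]^1}\varphi_1(g)\eta(\det g)\,dg=0 .
\end{equation}

Normalize the local inner product by
\[
\int_{N_{2n}\bs\GL_{2n}}\sW(g)\overline{\sW'(g)}\Psi(e_{2n}g)|\det g|\,dg=(\sW,\sW')_v\textstyle\int\Psi .
\]
The residue of the Rankin--Selberg integral then gives
\[
\tfrac{\kappa}{2n}\langle\varphi,\varphi'\rangle=\operatorname{Res}_{\sigma=1}L^S(\sigma,\pi_0\times\pi_0)\prod_{v\in S}(\sW_v,\sW'_v)_v .
\]
Summing over orthonormal bases, define
\begin{align*}
I_{\pi_0}(\Phi\otimes\Psi)&=\sum_\varphi\mathrm{JS}(1,\pi_0(\Phi^\flat)\varphi,\Psi,\eta)\,\overline{\sP_1(\varphi)},\\
I_{\pi_{0,v}}(\Phi\otimes\Psi)&=\sum_{\sW}\mathrm{JS}_v(1,\pi_{0,v}(\Phi^\flat)\sW,\Psi,\eta)\,\overline{\ell_v(\sW)} .
\end{align*}
We evaluate these on a datum $\cF$ by first forming $w\mapsto\int\cF(u,w)\,du$. Suppose that outside $S$ the vector component of $\cF$ is $\one_{\cO_R^n}$, and that $\Phi^\flat$ is bi-$K^S$-invariant and acts on $\pi_0^{K^S}$ by the scalar $\Lambda$. Dividing the two residue formulas gives
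\begin{equation}\label{eq:linfact}
I_{\pi_0}(\cF)=\tfrac12\,\Lambda\,\cL^S\prod_{v\in S}I_{\pi_{0,v}}(\cF_v).
\end{equation}

\subsection{Local relative characters}\label{ss:relchar}

Let $\pi_v$ be almost tempered. The doubling integral $\pi_v(\Phi^\flat)$ converges weakly on a neighborhood of $\Re s\ge0$, and it defines a holomorphic family of continuous maps $I(s)\to\pi_v\widehat\otimes\overline{\pi_v}$ \cite{Yam}. On the unitary side, a \emph{relative character} of type $\ub$ is a finite sum of functionals $\Phi\mapsto\alpha(\pi_v(\Phi^\flat))$, where $\alpha$ is continuous and transforms under $Q_1\times Q_2$ by $\psi_1\otimes\overline{\psi_2}$. It is determined by its values on $C_c^\infty(G(F_v))$, which do not depend on $s$.

By equivariance under the unipotent radicals, the value of a relative character on $\Phi_{\phi,s}$ depends only on $\phi$. The same is true of $I_{\pi_{0,v}}(\Phi_{\phi,s}\otimes\Psi)$. The latter is thus a generalized function of $(Z,w)$, and by \eqref{eq:equiv} it transforms by $\eta(\det h_2)$. The pairs with $Z$ regular and $w$ cyclic for $x$ form a torsor over $\cC$. So there is a unique generalized function $j_{\pi_{0,v},s}$ on $\cC(F_v)$, holomorphic in $s$, such that
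\begin{equation}\label{eq:j}
I_{\pi_{0,v}}(\cF)=\int_{Y'}j_{\pi_{0,v},s}(c(Z))\,\Omega(y)\,\phi_\cF(y)\,dy
\end{equation}
for all regular data. We put $j_v=j_{\pi_{0,v},0}$.

\begin{Prop}\label{prop:unique}
\begin{enumerate}
\item A relative character that vanishes on $\Phi_{\phi,0}$ for all regular $\phi$ is zero.
\item We have $j_v\neq0$. If $\pi_{0,v}\not\simeq\pi_{0,v}\otimes\eta$, then $j_v\ne j_{\pi_{0,v}\otimes\eta,0}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $V$ be a Hermitian space of dimension $2n$ over $R_v$. Consider the Weil representation of $G_{2n}\times G_V$ on $\cS(V^{2n})$, with trivial splitting characters. There is a $G_{2n}$-map $\lambda\mapsto\Phi_\lambda$ to $I(0)$, on which $G_V$ acts through $\chi\circ\det$. If $\chi_v=1$, it is the Siegel--Weil section, and the images span $I(0)$ as $V$ varies \cite{KS,LeeZhu}. Otherwise $R_v$ is split, $I(0)$ is irreducible, and we use the Godement section. In the linear model $\cS(M_{2n\times4n})$ this is
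\[
g\longmapsto|\det g|^n\int_{M_{2n}}\lambda((0,b)g)\,\eta(\det b)\,db .
\]

Let $J$ be a relative character, or a linear combination of $I_{\pi_{0,v}}$ and $I_{\pi_{0,v}\otimes\eta}$. Put $U=0$ in the first case and $U=F_n$ in the second. The unipotent radicals act on $\cS(V^n\times V^n)$ through the two Gram matrices, and the Gram map is submersive over $\beta_i$. Hence $J(\Phi_\lambda)$ depends only on the restriction of $\lambda$ to the pairs of $n$-tuples with Gram matrices $\beta_1,\beta_2$.

Choose such tuples $\mathbf x_1,\mathbf x_2$, with spans $W_1,W_2$. By Witt's theorem, restriction to the pairs $(\mathbf x_1,g\mathbf x_2)$ turns $J$ into a generalized function $J^V$ on $G_V\times U$. It transforms by a quadratic character under $H_1\times H_2$, where $H_i=\U(W_i)\times\U(W_i^\perp)$. In the first variable, the summand of $J$ belonging to $\pi_v$ factors through the maximal $\pi_v$-isotypic quotient $\pi_v\otimes\Theta(\pi_v)$ of $\cS(V^n)$. The big theta lift $\Theta(\pi_v)$ has finite length. So $J^V$ satisfies the finiteness hypothesis of Theorem \ref{thm:reg}.

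Suppose that $\lambda$ is compactly supported over invertible Gram matrices. Restriction to the big cell embeds $I(0)$ in $L^2(\Herm_{2n})$. The Fourier transform of $\Phi_\lambda$ is supported on the Gram matrices of the support of $\lambda$. It is smooth, because the Levi subgroup has open orbits there. So $\Phi_\lambda$ has the form $\Phi_{\phi,0}$. Consequently, if $J$ kills $\Phi_{\phi,0}$ for all regular $\phi$, then each $J^V$ vanishes over the regular set. By Theorem \ref{thm:reg} each $J^V$ is zero, and so $J=0$. This proves (1).

For (2), note that $I_{\pi_{0,v}}\neq0$, and that the functionals of inequivalent representations are linearly independent. It remains to see that over the regular $Z$, an equivariant generalized function cannot be supported on the non-cyclic $w$. Locally on $\cC$, we can choose $Z$ with constant stabilizer $F[x]^\times=\prod F_i^\times$, acting on $F_n\simeq\prod F_i$. The non-cyclic vectors are those with some $w_i=0$. The derivatives of the delta function in $w_i$ transform under $F_i^\times$ by non-unitary characters, whereas our character is quadratic.
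\end{proof}

\begin{Def}\label{def:J}
$J_v=J_v^{\ub}$ is the relative character, formed from members of the packet of $\Pi_v$, such that
\[
J_v(\Phi_{\phi,0})=\int j_v(c(Z))\,\phi(Z)\,dZ\qquad\text{for all regular }\phi .
\]
It is unique by Proposition \ref{prop:unique}, and we prove its existence in \S\ref{ss:Sh}. Its summands are the $J_{\pi_v}$. The associated distributions on $G_V(F_v)$ are normalized by
\begin{equation}\label{eq:JV}
J^V(f_1*f_2^*)=J(\Phi_{\lambda_1\otimes\bar\lambda_2}),\qquad \lambda_i(g^{-1}\mathbf x_i)=\int_{\U(W_i^\perp)}f_i(hg)\,dh .
\end{equation}
\end{Def}

In Theorems \ref{thm:GZ} and \ref{thm:per}, $\mathbf x_1=\mathbf x_2$ is a basis of $W$. With our measures, $\Wh_T(\Phi_\lambda)$ is the integral of $\lambda$ over the fiber above $T$. The fiber measure on the orbit of $\mathbf x_i$ is $|\det\beta_i|^n$ times the quotient measure, and $dZ$ carries the factor $|\det\beta_1\beta_2|^{-n}$. So on the regular set $J_v^V(g)=j_v(c(Z))$, where $T(Z)$ is the Gram matrix of $(\mathbf x_1,g\mathbf x_2)$.

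\subsection{The effect of twisting}

\begin{Lem}\label{lem:twist}
We have $j_{\pi_{0,v}\otimes\eta,s}=\eta(\det x)\,j_{\pi_{0,v},s}$.
\end{Lem}

\begin{proof}
For $\phi\in\cS(M_n\times M_n)$, let $\widehat\phi$ be its Fourier transform for the pairing $\psi(\tr(AB'+A'B))$. Let $\rho\phi$ be the pushforward of $\eta(\det A)\phi(A,B)\,dA\,dB$ under $x=AB$, so that
\[
\rho\phi(x)=\int_{\GL_n}\phi(g,g^{-1}x)\eta(\det g)\,dg .
\]
Fourier inversion in $B'$ gives, for invertible $b$,
\[
\int\rho\widehat\phi(x)\psi(\tr bx)\,dx=\eta(\det(-b))\,|\det b|^{-n}\int\rho\phi(x)\psi(-\tr b^{-1}x)\,dx .
\]
So $\rho\widehat\phi$ is determined by $\rho\phi$, by a rule that commutes with transposition. Put $\phi^t(A,B)=\phi({}^tB,{}^tA)$. Then $\rho(\phi^t)({}^tx)=\eta(\det x)\rho\phi(x)$, and $\phi\mapsto\phi^t$ commutes with the Fourier transform. For regular $\phi$ and $\phi_1=\eta(\det x)\phi$ we conclude that
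\begin{equation}\label{eq:hankel}
\rho\widehat{\phi_1}(x)=\eta(\det x)\,\rho\widehat\phi(x).
\end{equation}

Replacing $\pi_{0,v}$ by its twist amounts to multiplying $\Phi^\flat$ by $\eta\circ\det$. So we must show that $I_{\pi_{0,v}}$ kills
\[
f=(\eta\circ\det)\,\Phi_{\phi,s}^\flat-\Phi_{\phi_1,s}^\flat .
\]
We may assume $\Re s\gg0$. The function $f$ vanishes off the open cell of $G$. For $g=\bn(b_1)w_n\bm(y^{-1})\bn(b_2)$ one has
\[
\delta\iota(g,1)\in P_{2n}\,w_{2n}\,\bn\sm{b_2}{y}{y^*}{b_1},\qquad \eta(\det g)=\eta(\det yy^*).
\]
Integrate $\Phi^\flat_{\phi,s}$ at $g^{-1}$ against the Shalika characters, over the unipotent radical on the left and over $Q_2$ on the right. By \eqref{eq:equiv}, the result is $\rho\widehat\phi(yy^*)$ times a factor independent of $\phi$. By \eqref{eq:hankel}, these integrals vanish for $f$.

Now multiply $f$ by a smooth function of $\det yy^*$ that is $0$ near zero and $1$ outside a small neighborhood of zero. The product is a Schwartz function on the open cell with the same vanishing integrals, so $I_{\pi_{0,v}}$ kills it. Finally, $f$ and its derivatives decay on $G$ like a power of the norm whose exponent grows with $\Re s$. For $\Re s\gg0$ we may therefore remove the cutoff.
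\end{proof}

\subsection{Multipliers}\label{ss:mult}

We recall the results of \cite[\S\S2--3]{BPLZZ}. Consider the algebra of Weyl-invariant holomorphic functions of the infinitesimal character with moderate growth in vertical strips. For each real reductive group it contains an ideal $\mathcal M^\sharp$, defined by vanishing conditions, whose elements $\mu$ act on Schwartz functions so that $\pi_\infty(\mu\star f)=\mu(\pi_\infty)\pi_\infty(f)$.

Fix a level, an infinitesimal character, and Hecke eigenvalues at a set $\mathsf T$ of good primes. Suppose that no representation induced from cuspidal data on a proper Levi subgroup has these eigenvalues at almost all primes of $\mathsf T$. The isolation theorem gives an element of $\mathcal M^\sharp\otimes\mathcal H_{\mathsf T}$, where $\mathcal H_{\mathsf T}$ is the spherical Hecke algebra, with two properties. It takes the value $1$ at the given data, and it kills all of $L^2$ except the cusp forms with the given Hecke eigenvalues. The data need not come from an automorphic representation.

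Let $\Pi$ be a cuspidal, Galois invariant base change from $G$, and let $\mathsf T$ consist of almost all split primes. By \S\ref{ss:packets}, the hypothesis holds on both sides for the data defined by $\Pi$. The product of the two resulting elements is a multiplier for both groups, and it isolates $\Pi$ on both.

Multipliers also act on test data, through the first factor of $\iota$. Write $\cF=\sum f_i\cdot\cF_i$ by the Dixmier--Malliavin theorem, and put $\mu\star\cF=\sum(\mu\star f_i)\cdot\cF_i$. Since $(f\cdot\Phi)^\flat=f*\Phi^\flat$, this multiplies $\pi(\cF(r)^\flat)$ by $\mu(\pi)$.

\section{Relative trace formulas}\label{s:RTF}

In this section $\Re s\gg0$, and we treat both sides together.

\subsection{The geometric expansion}

A global datum is a product $\cF_\infty\otimes\bigotimes_{v\nmid\infty}\cF_v$ that is basic almost everywhere. We call it \emph{nice} if it is regular at one finite place and supported on the open orbit at another. Let $\mathrm{Eis}(g,\Phi)$ be the Siegel Eisenstein series. Write $q_i=\bn(b_i)\bm(h_i)$, and define
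\[
\mathbb D(\cF)=\int_{[Q_1]}\int_{[Q_2]}\sum_{r\in R^n}\mathrm{Eis}\big(\iota(q_1,q_2),\cF(h_1^{-1}r)\big)\,\chi(\det h_1)\overline{\psi_1(q_1)}\psi_2(q_2)\,dq_2\,dq_1,
\]
where the integrations over the $b_i$ are done first.

\begin{Prop}\label{prop:geom}
For nice $\cF$ we have $\mathbb D(\cF)=\sum_{a\in\cB(F)}\Orb(\cF,a)$. The sum and the integral over $(h_1,h_2)$ converge absolutely.
\end{Prop}

\begin{proof}
Integration over the $b_i$ leaves the Fourier coefficients of index $T(Z)$. Because of the regular place, those with singular index vanish, and only regular $(Z,r)$ contribute. The non-singular coefficients are the global $\Wh_T$. By \eqref{eq:equiv}, the integrand on $[\U_{\ub}]$ is
\[
\sum_{y\in Y^\reg(F)}\phi_\cF(yh)\,\chi(\det h_2).
\]
The restriction of $\cF(r)$ to the big cell is integrable, as are its derivatives, and it is uniformly locally constant at the finite places. So $\phi_\cF$ is bounded by a rapidly decreasing function whose finite part has compact support.

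A regular $y$ has closed orbit and trivial stabilizer. By the Hilbert--Mumford criterion, the weights of a maximal split torus that occur in $y$ contain $0$ in the interior of their convex hull. Hence $\|ya\|\gg\|a\|^\epsilon$ for $a$ in the split component of a Siegel set, uniformly for regular $y$ in a lattice. The sum of absolute values is therefore rapidly decreasing on $[\U_{\ub}]$. Now unfold, using the product formula for $\Omega$.
\end{proof}

\subsection{The spectral expansion}

For nice data, only the open orbit contributes to the Eisenstein series. Thus
\[
\mathrm{Eis}(\iota(g_1,g_2),\Phi)=\chi(\det g_2)\sum_{\gamma\in G(F)}\Phi^\flat(g_1^{-1}\gamma g_2).
\]
Here $\Phi^\flat$ and its derivatives are integrable on $G(\A_F)$, and $\chi\circ\det$ is trivial on $Q_2$. On the linear side we integrate over the center inside $Q_2$ first.

Call $\cF$ \emph{cuspidal} if the functions $\cF(r)^\flat$ map $L^2$ into the cuspidal spectrum. The usual expansion of the kernel then converges absolutely among rapidly decreasing functions. We obtain an absolutely convergent sum $\mathbb D(\cF)=\sum_\pi\mathbb D_\pi(\cF)$, where
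\[
\mathbb D_\pi(\cF)=\sum_{\varphi}\overline{\sP_{\beta_2}(\varphi)}\int_{[\U(\beta_1)]}\sum_{r\in R^n}\big(\pi(\cF(h^{-1}r)^\flat)\varphi\big)_{\beta_1}(h)\,\chi(\det h)\,dh .
\]
On the linear side the integral over the center converges, because $\cF(u,w)=0$ when $u=0$ or $w=0$.

We now remove the vector. For $t>0$, embedded diagonally in $F_\infty^\times$ with idele norm $|t|$, put $\cF_t(r)=\cF(tr)$. This operation preserves matching. On the linear side define an involution of data by
\[
(\tau\cF)(r)(g)=\chi(\det g)\,\cF(\bar r)(\bar g).
\]
It satisfies $\phi_{\tau\cF}(y)=\phi_\cF(\bar y)$ and $(\tau\cF)(r)^\flat(g)=\eta(\det g)\cF(\bar r)^\flat(\bar g)$.

\begin{Lem}\label{lem:limit}
Let $\cF$ be nice. On the unitary side, with $\Phi=\int\cF(r)\,dr$,
\[
\lim_{t\to0}|t|^{2n}\,\mathbb D_\pi(\cF_t)=\sum_\varphi\sP_{\beta_1}(\pi(\Phi^\flat)\varphi)\overline{\sP_{\beta_2}(\varphi)} .
\]
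On the linear side, if $\pi_0$ is a symplectic descent of a cuspidal $\Pi$,
\[
\lim_{t\to0}|t|^{2n}\,\mathbb D_{\pi_0}(\cF_t)=I_{\pi_0}(\cF)+I_{\pi_0\otimes\eta}(\tau\cF).
\]
\end{Lem}

\begin{proof}
After summing over $\varphi$, we are dealing with a Schwartz function of $r$ with values in the smooth vectors of the representation. The estimates below are continuous in this function, so we may write it as $\Xi(r)\varphi$.

On the unitary side, Poisson summation shows that $|t|^{2n}\sum_r\Xi(th^{-1}r)$ tends to $\int\Xi$. It has moderate growth in $h$, uniformly for $t\le1$. Since $\varphi_{\beta_1}$ is rapidly decreasing, dominated convergence applies.

On the linear side write $h=zg$ with $z>0$ and $g\in[\GL_n]^1$, and first take $z\ge1$. Poisson summation in $u$ gives, with $\Psi(w)=\int\Xi(u,w)\,du$,
\[
|t|^{2n}\sum_{u,w}\Xi(tz^{-1}g^{-1}u,\,tzwg)=|tz|^n\sum_{w\ne0}\Psi(tzwg)+O\big(|t/z|\cdot\|g\|^{N}\big)
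\]
for some $N$. The error contributes $O(|t|)$. The main term contributes the part of the integral $\mathrm{JS}(1,\varphi,\Psi,\eta)$ in which the central variable $tz$ is at least $t$. By Poisson summation in $w$ and \eqref{eq:twistzero}, the integral over $g$ decreases rapidly as $tz\to0$. So the limit is $\mathrm{JS}(1,\varphi,\Psi,\eta)$, which gives $I_{\pi_0}(\cF)$.

The automorphism $g\mapsto\bar g$ preserves $\pi_0$, the Shalika subgroup and its character. It exchanges $u$ with $w$, and $z$ with $z^{-1}$. So the range $z\le1$ gives $I_{\pi_0\otimes\eta}(\tau\cF)$.
\end{proof}

\subsection{Multipliers preserve transfer}

\begin{Prop}\label{prop:mult}
For $\Re s\gg0$ outside a discrete set, the following holds. If $\cF_\infty$ and $\cF_\infty'$ match, and $\mu$ is an archimedean multiplier for both groups, then $\mu\star\cF_\infty$ and $\mu\star\cF'_\infty$ match.
\end{Prop}

\begin{proof}
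We use the standard separation of characters. An absolutely convergent identity between spectral sums that holds for all spherical Hecke operators at almost all split places holds for each system of eigenvalues.

\emph{Step 1.} Fix a split finite place $v_1$. We claim that some datum $\Phi\otimes\Xi$ at $v_1$, with $\Phi^\flat$ in a supercuspidal Bernstein component of $C_c^\infty(\GL_{2n}(F_{v_1}))$, has a non-zero orbital integral.

Take a supercuspidal representation with a Shalika model. By \cite[Theorem 4.1]{PSP}, it is the $v_1$-component of a cuspidal representation of the unitary group $G$ on which $\sP_1\neq0$. Its base change $\Pi_1$ is cuspidal. The distribution $\sum_\varphi\sP_1(f\cdot\varphi)\overline{\sP_1(\varphi)}$, summed over $\cA_{\Pi_1}$, is non-zero. Fix $f$ at all places except a split place $v_2$, with $f_{v_1}$ as in the claim, so that a non-zero relative character at $v_2$ remains.

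By Proposition \ref{prop:unique} and holomorphy, this character is non-zero on some regular $\Phi_{\phi,s}$, for all $s$ outside a discrete set. By \eqref{eq:doubling} and Lemma \ref{lem:limit}, the $\Pi_1$-part of $\mathbb D$ is non-zero on a nice cuspidal datum. So $\mathbb D$ is non-zero on a Hecke translate of it, and Proposition \ref{prop:geom} proves the claim.

\emph{Step 2.} Use this datum at $v_1$ on both sides. Let $a\in\cB(F)$ be a point at which its orbital integral is non-zero. Such points are dense in $\cB(F_\infty)$ by weak approximation. Orbital integrals are continuous, so it suffices to prove the matching at $a$.

Let $\ub^a$ be the global pair attached to $a$ by \eqref{eq:orbits}. At the other finite places choose matching data for $\ub^a$ whose orbital integrals at $a$ equal $1$. We take them regular at a large finite set of places and basic elsewhere, using Theorem \ref{thm:FL}. At infinity keep the given data and their pair $\ub_\infty$.

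If the resulting collection of local pairs is global, transport the data to a global representative. If it is not, then by \eqref{eq:orbits} all unitary orbital integrals at rational points vanish, for any archimedean datum. We then read the unitary trace formula as $0=0$. In both cases the data are nice and cuspidal, and $\mathbb D(\cF)=\mathbb D'(\cF')$. The same holds after applying Hecke operators at split places.

Hence the spectral sides agree for each system of eigenvalues. The representations that contribute to one system, on either side, have the same cuspidal base change; note that those on the linear side are self-dual. By \S\ref{ss:packets} they have the same infinitesimal character. Multiplying by the value of $\mu$ and summing gives $\mathbb D(\mu\star\cF)=\mathbb D'(\mu\star\cF')$.

Finally, multiply the regular functions at one finite place by the indicator of a neighborhood of $a$, and shrink this neighborhood. By Proposition \ref{prop:geom} and dominated convergence, only the term $a$ survives in the limit. This is the required equality.
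\end{proof}

\section{Proof of the global results}\label{s:proofs}

\subsection{Comparison of relative characters}

Let $\Pi$ be a cuspidal base change from $G$, unramified outside $S$. For $\Phi_S=\bigotimes_{v\in S}\Phi_v$ put
\[
\mathbb J(\Phi_S)=\sum_{\pi\subset\cA_\Pi}\ \sum_{\varphi\in\pi^{K^S}}\sP_{\beta_1}(\pi_S(\Phi_S^\flat)\varphi)\,\overline{\sP_{\beta_2}(\varphi)} .
\]
This is a relative character in each variable.

\begin{Prop}\label{prop:compare}
Assume that $\Pi$ is Galois invariant, and let $\phi_v$, for $v\in S$, be regular functions on $M_n(E_v)$. Then $\mathbb J(\bigotimes\Phi_{\phi_v,0})=0$ unless $\Pi$ has a symplectic descent $\pi_0$, in which case
\[
\mathbb J\Big(\bigotimes_{v\in S}\Phi_{\phi_v,0}\Big)=2\,\cL^S\prod_{v\in S}\int j_v(c(Z))\,\phi_v(Z)\,dZ .
\]
\end{Prop}

\begin{proof}
By holomorphy, it suffices to prove the corresponding identity for $s$ as in Proposition \ref{prop:mult}. Write $\phi_v(Z)=\int\phi_v^+(Z,r)\,dr$ with $\phi_v^+$ regular on $Y$, and choose a regular $\phi'_v$ matching $\phi^+_v$. Use the associated data at $v\in S$. At one split place $v_0\notin S$ use $\Phi\otimes\one_{\cO_R^n}$ with $\Phi^\flat=\one_{K_{v_0}}$. Elsewhere use the basic data. This gives matching nice data $\cF$ and $\cF'$.

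Apply the multiplier of \S\ref{ss:mult} that isolates $\Pi$. By Proposition \ref{prop:mult}, the results are finite sums of matching nice data, and they are cuspidal. So for all $t>0$,
\[
\sum_{\pi\subset\cA_\Pi}\mathbb D_\pi(\cF_t)=\sum_{\BC(\pi_0)=\Pi}\mathbb D'_{\pi_0}(\cF'_t).
\]
Put $\Lambda=L^{S\cup\{v_0\}}(s+1/2,\Pi)\ne0$. Multiply by $|t|^{2n}$ and let $t\to0$. By Lemma \ref{lem:limit} and \eqref{eq:doubling}, the left side tends to $\Lambda\,\mathbb J(\bigotimes\Phi_{\phi_v,s})$. A term on the right vanishes unless $\pi_0$ is symplectic. If there is a symplectic descent, the right side tends to
\[
I_{\pi_0}(\cF')+I_{\pi_0\otimes\eta}(\cF')+I_{\pi_0}(\tau\cF')+I_{\pi_0\otimes\eta}(\tau\cF').
\]

We claim that these four terms are equal. They factor by \eqref{eq:linfact}, and $\tau$ fixes the data outside $S$. The orbital integrals of $\phi'_v$ are supported on the part of $\cB(F_v)$ indexed by $\ub$. By \eqref{eq:j}, Lemma \ref{lem:twist} and \eqref{eq:signs}, twisting multiplies the factor at $v$ by $\eta_v(\det\beta_1\beta_2)$. Applying $\tau$ multiplies it by
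\[
\Omega(y)\Omega(\bar y)=\eta_v\big(\det x\cdot\det(wx^{i+j}u)\big)=\eta_v(\det\beta_2).
\]
Both signs have product $1$ over $S$, which proves the claim. The proposition now follows from \eqref{eq:linfact}, \eqref{eq:j} and \eqref{eq:push}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Sh}}\label{ss:Sh}

Apply Proposition \ref{prop:unique} one variable at a time. It shows that a form which is a relative character in each variable is determined by its values on products of regular sections.

Suppose that $\sP_\beta\ne0$ on $\pi$. At split finite places $\pi_v$ has a Shalika model, so it is self-dual \cite[Theorem 1.1 and Proposition 6.1]{JR}. Hence $\Pi$ is Galois invariant. Since $\mathbb J\ne0$ for the pair $(\beta,\beta)$, Proposition \ref{prop:compare} proves (1).

Now let $\pi_0$ be a symplectic descent. Call a local pair $\ub$ \emph{relevant} if $j_v$ is non-zero on the open set of polynomials $c(Z)$ that it produces. These sets cover $\cC(F_v)$. So by Proposition \ref{prop:unique}, relevant pairs exist at every place. The map $Z\mapsto Z^*$ shows that relevance is symmetric in $\beta_1$ and $\beta_2$.

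Call an inert finite place \emph{flexible} if $\pi_{0,v}\not\simeq\pi_{0,v}\otimes\eta$. There are infinitely many such places, by strong multiplicity one. At a flexible place, Proposition \ref{prop:unique} and Lemma \ref{lem:twist} show that $j_v$ is non-zero on the set $\eta(\det x)=-1$. So both pairs with signs
\[
(\eta(\det\beta_1),\eta(\det\beta_2))=(+,-)\quad\text{and}\quad(-,+)
\]
are relevant there.

Fix a relevant pair at some place. Choose $S$ containing this place, and so large that the ring of $S$-integers of $E$ is principal. Choose relevant pairs at the other places of $S$. By adding one or two flexible places to $S$, we can arrange that $\prod_{v\in S}\eta_v(\det\beta_{i,v})=1$ for $i=1,2$. There is then a global pair, unimodular outside $S$, that has the chosen classes in $S$.

For this pair, each local integral in Proposition \ref{prop:compare} can be made non-zero. Fix regular sections at all places but one, and divide $\mathbb J$ by $2\cL^S$ and by their local integrals. The result is a relative character satisfying Definition \ref{def:J}. Transporting it to an isometric pair multiplies its regular restriction by a non-zero constant. So $J_v$ exists for all relevant pairs, and for the others $J_v=0$.

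For any global pair, $\mathbb J$ and $2\cL^S\prod_vJ_v$ now agree on products of regular sections. Hence they are equal. Inequivalent representations contribute independently, so for each $\pi\subset\cA_\Pi$ that is spherical outside $S$,
\begin{equation}\label{eq:master}
\sum_{\varphi\in\pi^{K^S}}\sP_{\beta_1}(\pi_S(\Phi_S^\flat)\varphi)\overline{\sP_{\beta_2}(\varphi)}=2\,\cL^S\prod_{v\in S}J_{\pi_v}(\Phi_v),\qquad \Phi_v\in I(0).
\end{equation}
Taking sections supported on the open orbit gives (2). The pair constructed above gives (3).\qed

\subsection{Proof of Theorem \ref{thm:per}}

Let $\beta$ be the Gram matrix of a basis of $W$, and let $\theta(g,h,\lambda)$ be the theta kernel on $G\times G_V$. Theta lifts in either direction preserve the base change up to contragredient. For cuspidal $\Pi$ the lifts are cuspidal. Indeed, by the tower property the alternative is an earlier occurrence, and this would give Satake parameters of absolute value $q^{\pm1/2}$ at a split place.

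If $\lambda$ corresponds to $f$ as in \eqref{eq:JV}, unfolding gives (compare \cite{CG})
\begin{equation}\label{eq:unfold}
\sP_\beta\big(\theta(\cdot,h,\lambda)\big)=\int_{[H]}\sum_{\gamma\in G_V(F)}f(h'^{-1}\gamma h)\,dh' .
\end{equation}
So an $H$-distinguished representation lifts to one with a non-zero Shalika period. The first assertion follows from Theorem \ref{thm:Sh}(1).

Now let $\Pi$ have a symplectic descent; in particular it is self-dual. The projections of $\theta$ to the cusp forms with base change $\Pi$, taken in $g$ or in $h$, then coincide. Call this projection $\theta_\Pi$. With our measure on $G_V$, the Rallis inner product formula \cite{Ich,Yam} reads
\begin{equation}\label{eq:Rallis}
\int_{[G_V]}\theta_\Pi(g_1,h,\lambda_1)\overline{\theta_\Pi(g_2,h,\lambda_2)}\,dh=L^S(1/2,\Pi)\sum_{\pi,\varphi}(\pi_S(\Phi_S^\flat)\varphi)(g_1)\overline{\varphi(g_2)},
\end{equation}
where $\Phi=\Phi_{\lambda_1\otimes\bar\lambda_2}$. Take Shalika periods in $g_1$ and $g_2$. By \eqref{eq:unfold} the left side becomes $\sum_\varphi\sP_H(f_1\cdot\varphi)\overline{\sP_H(f_2\cdot\varphi)}$. The right side is computed by \eqref{eq:master}. This is the theorem for $f=f_1*f_2^*$, and such functions span.\qed

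\subsection{Proof of Theorem \ref{thm:GZ}}\label{ss:GZ}

Put $d=[F:\Q]$, and let $\mathrm v_m$ be the volume of the compact group $\U(m)$. Let $\mathbf x$ be a basis of $W$, with Gram matrix $\beta$, and put $e(\beta)=\exp(-2\pi\tr_{F/\Q}\tr\beta)$.

\subsubsection{The cycle is a Shalika period}

For $\lambda\in\cS(V(\A_f)^n)^L$, let $Z_\lambda(g)$ be Kudla's generating series of special cycles of codimension $n$ \cite[\S4]{LL1}. By \cite[Theorem A and Corollary B]{Raum}, it is a holomorphic automorphic form on $G$ with values in a finite-dimensional subspace of $\mathrm{CH}^n(X_L)_{\mathbb C}$. For $h\in\U(\beta)(\A_F)$, its $\beta$-th Fourier coefficient at $\bm(h)$ is
\[
e(\beta)\sum_{g\in\U(W^\perp)(\A_f)\bs G_V(\A_f)/L}\lambda(g^{-1}\mathbf xh_f)\,Z(g),
\]
where $Z(g)$ is the $g$-translate of $\mathrm{Sh}(\U(W^\perp))$.

The cycle $Z(g)$ is invariant under left translation of $g$ by $\U(W)(F)$. This group acts freely on the index set, because $W$ is definite and $L$ is neat. The cycle in \eqref{eq:cycle} indexed by $g$ is the sum of the $Z(g')$ over the $\U(W)(F)$-orbits of indices $g'$ in $H(\A_f)gL$. So if $\lambda$ corresponds to $f$ as in \eqref{eq:JV}, integration over $h$ gives
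\begin{equation}\label{eq:cycSh}
\sP_\beta(Z_\lambda)=e(\beta)\,\mathrm v_n^{\,d}\,Z_W(f).
\end{equation}

The projection of $Z_\lambda$ to $\pi$ is $Z_{\lambda,\pi}=\sum_\varphi\Theta_\lambda(\varphi)\,\varphi$, where $\Theta_\lambda(\varphi)$ is the arithmetic theta lift. This projection is effected by a Hecke correspondence on $X_L$. Indeed, at good split places the spherical Hecke algebras of $G$ and $G_V$ act in the same way on $Z_\lambda$, and they cut out $\cA_\Pi$. Within $\cA_\Pi$, the theta lifts of the finite parts of distinct members are irreducible and inequivalent, or zero \cite[\S3]{LL1}.

We define $Z_W(f)_\pi$ as the image of $Z_W(f)$ under this correspondence. Then \eqref{eq:cycSh} holds for the $\pi$-components, and (1) follows from Theorem \ref{thm:Sh}(1).

\subsubsection{The height formula}

Let $\Phi=\Phi_{\lambda_1\otimes\bar\lambda_2}$, where at the real places we use the Gaussian on the positive definite space. The arithmetic inner product formula \cite[Theorem 1.5, Remarks 1.6 and 1.9]{LL2} is the Rallis formula for the Tamagawa measure, with the $L$-value replaced by its derivative. In our notation it reads
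\[
\langle Z_{\lambda_1,\pi}(g_1),Z_{\lambda_2,\pi}(g_2)\rangle=\frac{(L^S)'(1/2,\Pi)}{\Delta^S}\sum_{\varphi\in\pi^{K^S}}(\pi_S(\Phi_S^\flat)\varphi)(g_1)\overline{\varphi(g_2)} .
\]
We take Shalika periods in both variables and apply \eqref{eq:master}. It remains to treat the factors at the real places.

Let $v$ be real, and let $V^+$ be the positive definite space of dimension $2n$. The representation $\pi_{0,v}$ depends only on $n$: it is induced from the discrete series of $\GL_2(\mathbb R)$ of weights $2,4,\dots,2n$. A non-zero theta lift to $\U(V^+)$ of a member of the packet has the infinitesimal character of the trivial representation, and so is trivial. Hence only $\pi_v$ contributes to $J_v^{V^+}$, and $J_v^{V^+}$ is a constant function $c_n$. This constant is the value of $j_v$ on polynomials with roots in $(0,1)$, so it depends only on $n$.

In \eqref{eq:JV} the Gaussian corresponds to the constant function $e^{-2\pi\tr\beta}/\mathrm v_n$. Therefore
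\[
J_{\pi_v}(\Phi_v)=c_n\,(\mathrm v_{2n}/\mathrm v_n)^2\,e^{-4\pi\tr\beta}.
\]
Together with \eqref{eq:cycSh}, this gives the formula in (2) with $C_n=c_n\mathrm v_{2n}^2/\mathrm v_n^4$.

To see that $c_n\ne0$, we use \cite[Proposition B.3]{LXZ2}. It gives an $H$-distinguished cuspidal representation of a totally definite unitary group that is trivial at a chosen real place $v$ and supercuspidal at a split place. Its base change is cuspidal. Its theta lift to $G$ is non-zero by \eqref{eq:unfold}, and has $v$-component $\pi_v$. So the factor at $v$ in Theorem \ref{thm:per} is the constant $c_n$, and it cannot vanish. This proves (2).

\subsubsection{Non-vanishing of the local factors}

For a member $\pi'_v$ of the local packet, let $B(\pi'_v)$ be the set of isometry classes $\beta$ with $J^{(\beta,\beta)}_{\pi'_v}\ne0$.

Suppose that $J^{(\beta_1,\beta_2)}_{\pi_v'}\ne0$. As in \S\ref{ss:Sh}, extend the pair to a global pair that is relevant throughout $S$. Extend $\pi'_v$ to $\pi'\subset\cA_\Pi$ with all local factors non-zero. By \eqref{eq:master}, both $\sP_{\beta_1}$ and $\sP_{\beta_2}$ are non-zero on $\pi'$. Applying \eqref{eq:master} to the pairs $(\beta_i,\beta_i)$ shows that $\beta_1,\beta_2\in B(\pi'_v)$. Thus at every place some member has $B\neq\emptyset$, and at a flexible place some member has $|B|=2$.

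Next we show that at a finite place $|B|$ is constant on the packet. At a split place the packet is a singleton. At a non-split place, the parameter of $\pi_v$ is a sum of unramified characters, together with one two-dimensional Steinberg parameter if $v\in S_\pi$ \cite{Liu}. At most one unramified character is conjugate-symplectic. So the packet has at most two members, and they are exchanged by a similitude whose factor is not a norm \cite{Kal}.

Take this similitude to be $\diag(1_n,t1_n)$ with $t\in F^\times$. Conjugation by it preserves $\cA_\Pi$, and it carries the Shalika periods for $\beta$ to those for $t^{\pm1}\beta$. Applied to the global $\pi'$ above, it gives a bijection between the two sets $B$.

So $B(\pi_v)$ is non-empty at every finite place, and it contains both classes at a flexible place. Enlarge $S$ so that it contains a flexible place and the $S$-integers of $E$ are principal. There is then a totally positive global $\beta$, unimodular outside $S$, whose class lies in $B(\pi_v)$ for all finite $v\in S$. By the Hasse principle it is the Gram matrix of a subspace $W\subset V$.

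For finite $v\in S$, the functional $J_{\pi_v}$ is non-zero on $I(0)$. So it is non-zero on the Siegel--Weil sections of some space to which $\pi_v$ has a non-zero theta lift. By theta dichotomy this space is $V_v$ \cite[\S1.1]{LL2}. Hence $J^V_{\pi_v}\ne0$, and by polarization $J^V_{\pi_v}(f_v*f_v^*)\ne0$ for some $f_v$.

Finally, $L(1/2,\Pi)=0$ and the local $L$-factors are finite at $1/2$. So $(L^S)'(1/2,\Pi)$ vanishes exactly when $L'(1/2,\Pi)$ does. This proves (3).\qed

\appendix

\section{A regularity result for relative characters}

Let $F$ be a local field of characteristic zero; if $F=\mathbb C$, we regard everything as defined over $\mathbb R$. Let $V$ be a Hermitian space of dimension $2n$ over a quadratic \'etale algebra $R$. Let $W_1,W_2\subset V$ be non-degenerate of dimension $n$, and put $H_i=\U(W_i)\times\U(W_i^\perp)$. We call $g\in G_V$ regular if the endomorphism $\mathrm{pr}_{W_1}\mathrm{pr}_{gW_2}$ of $W_1$ has simple eigenvalues different from $0$ and $1$. Let $U$ be zero or, if $R$ is split, the standard representation of $\U(W_1)=\GL_n$ or its dual.

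\begin{Thm}\label{thm:reg}
Let $\zeta$ be a generalized function on $G_V\times U$ that transforms under $H_1\times H_2$ by a character of order at most two. Suppose that $\zeta$ is killed by an ideal of finite codimension in the Bernstein center or, in the archimedean case, by a non-zero polynomial in the Casimir operator. If $\zeta$ vanishes on $G_V^\reg\times U$, then $\zeta=0$.
\end{Thm}

The proof is a homogeneity argument of Harish-Chandra's type. For $U=0$, the inequality behind Lemma \ref{lem:exp} is found in \cite{Sek,JR,AG}. Adapting the grading to a vector follows Baruch \cite{Bar}.

\subsection{Descent}

Suppose that $\zeta\ne0$, and let $\Sigma\subset G_V$ be the closure of the projection of its support. The set $\Sigma$ is closed and invariant, so it contains points with closed orbit. Choose one whose stabilizer has the least dimension. After moving $W_2$, we may assume that this point is $1$.

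Let $\epsilon_i$ be the reflection with fixed space $W_i$. Then $\epsilon_1\epsilon_2$ is semisimple. Put $H=H_1\cap H_2$, with Lie algebra $\fh$, and let $\fp\subset\mathrm{Lie}\,G_V$ be the space of elements that anticommute with both $\epsilon_i$. Then $\mathrm{Lie}\,G_V=(\fh_1+\fh_2)\oplus\fp$, orthogonally for the trace form.

Decompose $V$ by the eigenvalues of $\epsilon_1\epsilon_2$. Over $\overline F$, the pair $(H,\fp)$ is a product of factors of two types:
\begin{enumerate}
\item[(a)] $\GL(M)$ acting on $\mathrm{End}(M)$, with $\dim M=k$;
\item[(b)] $\GL(M_0)\times\GL(M_1)$ acting on the odd endomorphisms of $M=M_0\oplus M_1$, with $\dim M_0=\dim M_1=k$.
\end{enumerate}
Type (b) comes from the eigenvalues $\pm1$, and the two dimensions are equal because $\tr\epsilon_1=\tr\epsilon_2=0$. If $R$ is split, the factors have these forms over finite extensions of $F$. When $U\neq0$, it is the sum of the spaces $M$ of type (a) and $M_0$ of type (b), after dualizing if necessary.

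Write $\fp=\fz\oplus\fp'$, where $\fz=\fp^H$ commutes with $\fp$. Since $1$ is not regular, $d=\dim\fp'$ is positive. Let $\cN\subset\fp'$ be the nilpotent cone. The map $(h_1,y,h_2)\mapsto h_1e^yh_2$ is submersive for $y$ in an invariant neighborhood of $0$ in $\fp$. So $\zeta$ restricts to a non-zero $H$-equivariant generalized function $\zeta_0(y,u)$.

If $e^y\in\Sigma$, then $e^{y_s}\in\Sigma$, where $y_s$ is the semisimple part of $y$. The stabilizer of $e^{y_s}$ is isomorphic to the centralizer of $y_s$ in $H$. By minimality $y_s\in\fz$. Thus $\zeta_0$ is a generalized function on $\fz_0\times\fp'\times U$ supported on $\fz_0\times\cN\times U$, where $\fz_0$ is a small neighborhood of $0$ in $\fz$.

\subsection{Exponents on the nilpotent cone}

Let $\cE$ be the space of generalized functions on $\fp'\times U$ that have the given equivariance under $H$ and are supported on $\cN\times U$.

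\begin{Lem}\label{lem:exp}
The group $H$ has finitely many orbits on $\cN\times U$. The elements of $\cE$ with a given bound on their transversal order form a finite-dimensional space, stable under the dilations $\zeta(y,u)\mapsto\zeta(t^2y,u)$. Every eigencharacter has absolute value $|t|^{-2a}$ with $a>d/2$. In the real case it equals $t^{-2a}$ for $t>0$.
\end{Lem}

We call $a$ the \emph{exponent} of the eigencharacter.

\begin{proof}
We first show that each orbit has a point $(e,u)$ and a cocharacter $\lambda$ of $H$ with the following properties, where \emph{degree} means half the weight of $\lambda$:
\begin{enumerate}
\item $e$ has degree $1$, and $u$ has degree $0$;
\item the centralizer of $e$ in $\fh\oplus\fp$ lies in degrees $\ge0$;
\item $U/\fh_eu$ lies in degrees $<0$.
\end{enumerate}
If $U=0$, take a graded $\mathfrak{sl}_2$-triple. The finiteness of orbits is classical in this case.

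Otherwise we treat each factor separately. Let $C$ be the algebra of endomorphisms of $M$ commuting with $e$. Write $M$ as a sum of Jordan blocks $B_i$, with generators $b_i$ that are even or odd in type (b). Since $C$ contains the projections, $Cu=\bigoplus e^{\nu_i}B_i$ with $0\le\nu_i\le\dim B_i$. Give $b_i$ the degree $-\nu_i$. Then $Cu$ is the part of $M$ of degree $\ge0$.

Consider a homomorphism $b_i\mapsto e^rb_j$. It sends $e^{\nu_i}b_i$ into $Cu$, so $r+\nu_i\ge\nu_j$. This proves (2). The part of $u$ of positive degree has the form $ecu$ with $c\in C$, where $ec$ is even in type (b). So $1-ec\in H_e$ carries $u$ to its part of degree $0$. This gives (1) and (3). After rescaling the blocks, the coordinates of $u$ are $0$ or $1$, so there are finitely many orbits.

The map $(y,u')\mapsto(t^2\lambda(t)^{-1}y,\lambda(t)^{-1}u')$ fixes $(e,u)$, and up to sign it acts on $\cE$ as the dilation. The normal space $N$ to the orbit is an extension of $\fp'/[\fh,e]$ by $U/\fh_eu$. By (2) and duality, $\mathrm{ad}\,e$ maps $\fh(i)$ onto $\fp(i+1)$ for $i\ge0$. Together with (3), this shows that all weights of our map on $N$ are positive.

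Filter $\cE$ by orbits and by transversal order. Each graded piece embeds in a space of derivatives of fixed order of the delta function on $N$; in the $p$-adic case there are no derivatives. So the pieces are finite-dimensional, and their exponents are at least half the sum of the weights on $\fp'/[\fh,e]$. The degrees on $\fh$ and on $\fp'$ sum to zero, so this number is $d-\sigma$, where
\[
\sigma=\sum_{i\geq0}i\dim\fh_e(i)=\sum_{i\ge0}i\,\big(\dim\fh(i)-\dim\fp(i+1)\big).
\]

It remains to show that $\sigma<d/2$, which we check over $\overline F$ for each factor with $\fp'\neq0$. In type (a), let $a_1,\dots,a_k$ be the degrees on $M$, where $k\geq2$. Then
\[
\sigma=\sum_{i<j}\min(1,|a_i-a_j|)\le\frac{k(k-1)}2<\frac{k^2-1}2 .
\]
In type (b), let $a_i$ and $a'_i$ be the degrees on $M_0$ and $M_1$. Then
\begin{align*}
\sigma&=\sum_{i<j}|a_i-a_j|+\sum_{i<j}|a'_i-a'_j|-\sum_{i,j}|a_i-a'_j|+\sum_{i,j}\min(1,|a_i-a'_j|)\\
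&=-\int_{\mathbb R}\big(\#\{i:a_i\le t\}-\#\{j:a'_j\le t\}\big)^2dt+\sum_{i,j}\min(1,|a_i-a'_j|).
\end{align*}
The last sum is at most $k^2$. If the integral vanishes, the two multisets agree, and some term of that sum is $0$. So $\sigma<k^2=\frac12\dim\fp'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:reg}}

After shrinking $\fz_0$, the function $\zeta_0$ has bounded transversal order. By Lemma \ref{lem:exp} it is a finite sum $\sum\alpha_i(z)\zeta_i(y,u)$, with $\alpha_i$ generalized functions on $\fz_0$ and $\zeta_i\in\cE$.

Near $e^{\fz_0}$ we use the coordinates $e^{X_1}e^{z+y}e^{X_2}$, where $X_1\in\fh_1$, $y\in\fp'$, and $X_2$ lies in a complement of $\fh$ in $\fh_2$. Since $z$ commutes with $\fp'$, the $y$-directions at $e^z$ are orthogonal to all the others. So the trace form identifies a covector in the $y$-directions with the same element of $\fp'\subset\mathrm{Lie}\,G_V$.

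\emph{The non-archimedean case.} By \cite[Theorem A]{AGS}, the wave front set of a distribution that is finite under the Bernstein center consists of nilpotent covectors. Apply this to $\zeta$ paired with any test function on $U$.

Pair $\zeta_0$ with a test function in $z$ to get $0\ne\zeta_1\in\cE$. For each test function on $U$, the wave front set of $\zeta_1$ at $y=0$ lies in $\cN$. So if $\varphi$ is supported near a non-nilpotent element of $\fp'$, the Fourier transform $\widehat\zeta_1$ in $y$ kills $\varphi(t^{-2}\,\cdot)$ for all large $t$. As $\zeta_1$ is finite under dilations, the same holds for all $t$. Hence $\widehat\zeta_1\in\cE$.

The span of the dilates of $\zeta_1$ contains an eigenvector, of exponent $a$ say. Its Fourier transform lies in $\cE$ and has exponent $d-a$. Both exponents exceed $d/2$, which is a contradiction.

\emph{The archimedean case.} The Casimir operator acts on $\zeta_0$ through an operator $\mathcal D$ of order two in $(z,y,u)$ with smooth coefficients. At $y=0$, its part of order two in $y$ is the Laplacian $\square$ of the trace form $Q$ on $\fp'$. Hence, after the substitution $y\mapsto ty$, the operator $t^2\mathcal D$ tends to $\square$ as $t\to0$.

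Expand $\zeta_0(z,ty,u)$ as a finite sum of terms $t^{-a}(\log t)^j\zeta_{a,j}$. The coefficient of the dominant term as $t\to0$ is homogeneous in $y$, and it is killed by a power of $\square$. Pair it with a test function in $z$ and apply a suitable power of $\square$. We obtain $0\neq\zeta_1\in\cE$, homogeneous of some degree $-a$, with $\square\zeta_1=0$.

Since $Q$ vanishes on $\cN$, there is a least $r\ge1$ with $Q^r\zeta_1=0$. Then
\[
0=\square(Q^r\zeta_1)=2r(2r-2+d-2a)\,Q^{r-1}\zeta_1,
\]
so $a=d/2+r-1$. The non-zero element $Q^{r-1}\zeta_1\in\cE$ therefore has exponent $d/2-(r-1)\le d/2$. This contradicts Lemma \ref{lem:exp}.\qed

\end{document}
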